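# Fibered knots, open books and Heegaard genus: the sharp bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed orientable 3-manifold of Heegaard genus $g$ contains a fibered knot of genus $\lceil 3g/2\rceil$, and has an open book whose page has first Betti number $3g$. Both bounds are optimal for every $g$. For $g\ge2$ they are attained whenever the splitting has sufficiently large Hempel distance. In particular, every lens space contains a fibered knot of genus two. This disproves a conjecture of Baker and determines the minimal genus of a fibered knot in every lens space.

## 1. Introduction

Throughout, $M$ is a closed, connected, oriented 3-manifold. A *fibered knot* is the binding of an open book with connected binding, so it is null-homologous. Write $g(M)$ for the Heegaard genus, $\operatorname{op}(M)$ for the least genus of a fibered knot, and $\operatorname{obg}(M)$ for the *open book genus*, the least first Betti number of a page. Two pages form a Heegaard surface, so
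$$g(M)\le \operatorname{obg}(M)\le 2\operatorname{op}(M).$$

### Previous results

Morimoto [Mo] found lens spaces, such as $L(19,7)$, that contain no genus one fibered knot. Baker [Ba] determined which lens spaces contain one. He asked for the value of $\operatorname{op}$ on every lens space, and conjectured that it is unbounded, as the braid index of two-bridge links is. Nozaki [No] showed that the homological analogue of $\operatorname{op}$ equals one for all lens spaces.

Rubinstein [Ru] began the comparison of $\operatorname{obg}$ with $g$, showing that most manifolds of Heegaard genus two have $\operatorname{obg}>2$; see also [Oz]. Open books with sufficiently complicated monodromy have $\operatorname{obg}=g$ [J2, Ce]. In the other direction, the two sides of the splitting induced by an open book can be exchanged by an isotopy. The results of [HTT, J1] on such exchanges, together with [ST], therefore give $\operatorname{obg}\ge 2g$ for splittings of large distance. I know of no larger lower bound in genus $g\ge2$, and of no upper bound in terms of $g$ alone, even for $g=1$.

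### New results

Consider the following condition on a compact, connected, oriented surface $\Sigma$ with nonempty boundary:
$$\operatorname{genus}(\Sigma)\ge g\qquad\text{and}\qquad b_1(\Sigma)\ge 3g. \tag{$*$}$$

**Theorem A.** *If $M$ has a Heegaard splitting of genus $g$, then every surface satisfying $(*)$ is the page of an open book of $M$.*

For a splitting $M=H_0\cup_FH_1$ of genus at least two, let $d$ denote distance in the curve graph of $F$. Let $\mathcal D_i$ be the set of essential curves bounding disks in $H_i$. The *Hempel distance* is $d(F)=d(\mathcal D_0,\mathcal D_1)$. It takes arbitrarily large values in each genus [He].

**Theorem B.** *For $g\ge2$ and $n\ge0$ there is a constant $D(g,n)$ with the following property. If $M$ has a genus $g$ splitting of distance at least $D(g,n)$, then every page $\Sigma$ of an open book of $M$ with $b_1(\Sigma)\le n$ satisfies $(*)$.*

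Thus, for $g\ge2$, condition $(*)$ describes exactly the surfaces that are pages for all manifolds of Heegaard genus $g$.

**Corollary C.** *For every $M$,*
$$\operatorname{obg}(M)\le 3g(M),\qquad \operatorname{op}(M)\le\left\lceil \tfrac32\, g(M)\right\rceil .$$
*Both bounds are attained in every Heegaard genus. Both are equalities if $M$ has a splitting of genus $g\ge2$ and distance at least $D(g,3g)$.*

*Proof.* The bounds follow from Theorem A. Under the distance hypothesis, Theorem B gives $3g\le\operatorname{obg}(M)\le3g(M)\le 3g$, and hence both equalities. Genus zero is trivial.

In genus one, take $L(19,7)$, which has $\operatorname{op}\ge2$ by [Mo]. By stabilization, it remains only to exclude a pair of pants as page. Such an open book gives surgery on a $0$-framed unknot and three integrally framed meridians [Oz]. This is a lens space of order $19$ only if some meridian has framing $\pm1$. Two blow-downs then give $L(rs-1,r)$ for some integers $r,s$. So $r$ divides $18$ or $20$, whereas $L(19,7)$ requires $r\equiv\pm7,\pm8 \pmod{19}$. ∎

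**Corollary D (answer to Baker's question).** *Let $L\ne S^3$ be a lens space. Then $\operatorname{op}(L)=1$ if $L$ is homeomorphic to $L(2rs+r+s,\,2s+1)$ for some integers $r,s$. Otherwise $\operatorname{op}(L)=2$.*

*Proof.* By [Ba], $L$ contains a genus one fibered knot exactly when it is the double branched cover of a two-bridge link with Conway symbol $(r,2,s)$, where $r$ and $s$ are arbitrary integers. These are the listed spaces. Theorem A gives the rest. ∎

The distance of a random Heegaard splitting tends to infinity [Ma]. So a random manifold of genus $g\ge2$ has $\operatorname{obg}=3g$ and $\operatorname{op}=\lceil3g/2\rceil$ with probability tending to one. Theorem B also shows that the number of binding components needed for a planar open book is unbounded, already in Heegaard genus two.

Theorem A is proved by placing a punctured Heegaard surface inside a page and regluing along it, in the spirit of a Stallings twist [St]. The proof of Theorem B uses Gabai's thin position [Ga], a counting argument of Kneser–Haken type, and intersections of pages with surfaces as in the theory of open book foliations [IK].

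## 2. Proof of Theorem A

Plumbing a Hopf band attaches an arbitrary orientable 1-handle to the page and does not change $M$. If $\Sigma$ satisfies $(*)$ and $b_1(\Sigma)>3g$, then it can be cut along an arc to give a connected surface that still satisfies $(*)$. We may therefore assume $b_1(\Sigma)=3g$. We may also assume $g\ge1$. Then $\Sigma$ is obtained by adding $g$ tubes to a surface $B$ with $b_1(B)=g$.

**The page.** Choose disjoint arcs $a_1,\dots,a_g$ cutting $B$ into a disk. Push $a_i$ slightly to one side, keeping its endpoints fixed, to obtain an arc $b_i$. Then $a_i\cup b_i$ bounds a thin bigon $\Delta_i$. Attach the $i$th tube with one foot inside $\Delta_i$ and the other outside all the bigons. Let $\mu_i$ be its meridian.

There are disjoint properly embedded arcs $d_1,\dots,d_g\subset\Sigma$ with
$$|d_i\cap a_j|=\delta_{ij},\qquad d_i\cap b_j=\emptyset .$$
The arc $d_i$ starts near an endpoint of $a_i$, crosses $a_i$ into $\Delta_i$, runs through the tube, and returns to $\partial\Sigma$ outside the bigons.

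Choose thin strips $N(a_i)$ and $N(b_i)$ that meet $\partial\Sigma$ in the same intervals. Choose an orientation-preserving homeomorphism
$$\phi_0:\partial\Sigma\cup\bigcup N(a_i)\longrightarrow\partial\Sigma\cup\bigcup N(b_i)$$
that fixes $\partial\Sigma$ and takes $a_i$ to $b_i$. Let $S_a$ and $S_b$ be the closures of the complements of the two systems of strips. Each is a disk with $g$ tubes. Every homeomorphism $\psi:S_a\to S_b$ agreeing with $\phi_0$ on $\partial S_a$ gives a monodromy $\phi=\phi_0\cup\psi$.

**The manifold.** Let $W$ be $\Sigma\times[0,1]$ with each segment $\{x\}\times[0,1]$, $x\in\partial\Sigma$, collapsed to a point. It is a handlebody of genus $3g$. The open book manifold $M_\phi$ is obtained from $W$ by identifying $(x,1)$ with $(\phi(x),0)$.

First make this identification only on the strips, and call the result $Y$. This folds shut the disjoint annuli $(N(a_i)\times1)\cup (N(b_i)\times0)$. It has the same effect as attaching 2-handles along their cores
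$$\ell_i=(a_i\times1)\cup(b_i\times0).$$
The disjoint disks $d_i\times[0,1]$ meet $\ell_j$ in $\delta_{ij}$ points, so these 2-handles cancel 1-handles of $W$. Hence $Y$ is a handlebody of genus $2g$. Its boundary is the union of $S_a$ and $S_b$ along one circle.

In $W$, the curve $\ell_i$ is homotopic to $\mu_i$. So every $\mu_i$ is null-homotopic in $Y$. The curve $\partial S_a$ lies in the normal closure of the $\mu_i$ in $\pi_1(S_a)$, so by Dehn's lemma it bounds a disk $E\subset Y$. This disk cuts $Y$ into two genus $g$ handlebodies $H$ and $H'$, with
$$\partial H=S_a\cup E,\qquad \partial H'=S_b\cup E.$$

None of this depends on $\psi$, and $M_\phi$ is obtained by gluing $H$ to $H'$ by $\psi\cup\mathrm{id}_E$. Every orientation-reversing homeomorphism $\partial H\to\partial H'$ is isotopic to one that is the identity on $E$. So every manifold with a genus $g$ splitting occurs as some $M_\phi$. ∎

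## 3. A homological obstruction

The rest of the paper proves Theorem B. Fix a splitting $M=H_0\cup_FH_1$ of genus $g\ge2$. Fix an open book with binding $K$, monodromy $\phi$ and pages $\Sigma_\theta$, $\theta\in\mathbb R/\mathbb Z$, where $b_1(\Sigma)\le n$. Each page includes $K$. Put
$$k=2^{3gn}+6 .$$
The word *bounded* always means bounded in terms of $g$ and $n$ only.

Let $h:M\to[0,1]$ be a sweepout. Thus $h^{-1}(i)$ is a core bouquet of circles of $H_i$, and $h^{-1}(0,1)=F\times(0,1)$. We identify each level $F_t=h^{-1}(t)$ with $F$.

A *spine* of $F_t$ is a bouquet of $2g$ circles whose complement is a disk. It meets every essential curve in $F_t$. A *sector* is a component of the complement of a finite nonempty union of pages. A sector *carries* the level $t$ if it contains a spine of $F_t$. This is analogous to spanning in [J1]. Disjoint sectors cannot carry the same level.

**Proposition 3.1.** *If $k$ disjoint sectors each carry a level, then $\Sigma$ satisfies $(*)$.*

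*Proof.* Use coefficients $\mathbb Z/2$. Cut $M$ along a page so that the sectors become $\operatorname{int}\Sigma\times J_i$, for disjoint open intervals $J_i\subset(0,1)$. Let $\Gamma_i\subset F_{t_i}$ be a spine in the $i$th sector. For $y\in H_1(F)$, let $y^i$ be the cycle in $\Gamma_i$ representing $y$. Projection gives a linear map
$$v_i:H_1(F)\to H_1(\Sigma).$$

Let $L=\ker(H_1(F)\to H_1(H_0))$. It has dimension $g$, and $L^\perp=L$. For $x\in L$, the cycle $x^i$ bounds a 2-chain $C_i(x)$ in the handlebody $h^{-1}[0,t_i]$, unique up to homology. Define $\xi_i^0,\xi_i^1:L\to H_1(\Sigma)^*$ by the intersection numbers
$$\xi_i^\epsilon(x)(e)=C_i(x)\cdot(e\times\epsilon).$$
Then
$$\xi_i^1(x)=\xi_i^0(x)\circ\phi_*,\qquad \xi_i^0(x)(e)+\xi_i^1(x)(e)=v_i(x)\cdot e. \tag{1}$$
The second identity holds because both sides equal $x^i\cdot(e\times[0,1])$.

There are at most $2^{3gn}$ possible pairs $(v_i,\xi_i^0)$. So two indices $i,j$, with $t_i<t_j$, have the same maps $v,\xi^0,\xi^1$. The chain $C_i(x)$ lies below $F_{t_j}$, and $C_j(x)$ can be chosen to cross $F_{t_i}$ in a cycle representing $x$. Hence
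$$C_i(x)\cdot y^j=0,\qquad C_j(x)\cdot y^i=x\cdot y .$$
In the complement of $\Gamma_i$, the cycle $y^j$ can be pushed to one end of $\Sigma\times[0,1]$. In the complement of $\Gamma_j$, the cycle $y^i$ can be pushed to the other end. So we can write $\{\xi^0,\xi^1\}=\{\eta,\zeta\}$ with
$$\eta(x)(vy)=0,\qquad \zeta(x)(vy)=x\cdot y\qquad(x\in L,\ y\in H_1(F)). \tag{2}$$

By (1) and (2), $vx\cdot vy=x\cdot y$ whenever $x\in L$. An element $y$ in the radical of the form $(y,z)\mapsto vy\cdot vz$ therefore lies in $L^\perp=L$. It then satisfies $y\cdot z=0$ for all $z$, so $y=0$. Thus $v$ is injective and $\operatorname{genus}(\Sigma)\ge g$.

By (2), $\zeta$ is injective. By the first identity in (1), so is $\eta$. The $g$-dimensional space $\eta(L)$ annihilates the $2g$-dimensional image of $v$. Therefore $b_1(\Sigma)\ge3g$. ∎

It remains to isotope the open book so that, when $d(F)$ is large, such sectors exist.

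## 4. Positioning the open book

### Graphs in $F$

Graphs are finite and may have circle components. A graph $G\subset F$ is *essential* if it contains an essential simple closed curve. Otherwise it lies in a disk, and so misses a spine.

The graph *fills* if some component has a regular neighborhood of genus $g$. This depends only on the ribbon structure of $G$, that is, on the cyclic orders at its vertices. For connected $G$, filling is equivalent to each of the following:

- all complementary regions are disks;
- $\pi_1G\to\pi_1F$ is onto;
- the image of $\pi_1G$ has finite index in $\pi_1F$.

A graph that does not fill misses an essential simple closed curve.

Let $w(G)$ be the least number of open edges whose deletion leaves a graph that does not fill. For any set of edges whose deletion has this effect, some essential simple closed curve meets $G$ only in those edges, and at most once in each. Indeed, if a curve crosses an edge twice, surger it along the segment between two consecutive crossings. One of the two resulting curves is essential and has fewer crossings.

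We also use the standard fact that curves with bounded intersection number are at bounded distance [He].

### Thin position

Isotope the open book so that $K$ misses the two cores and $h|K$ is Morse with distinct critical values. Among such positions, first minimize the number of critical points. Then minimize the number of pairs consisting of a minimum and a higher maximum. From now on $K$ is fixed.

Read from the bottom, the critical points form *blocks*, each a string of minima followed by a string of maxima. Choose levels $s_0<s_2<\dots<s_{2r}$ with exactly one block between consecutive levels.

After a small isotopy, each core is crossed transversely by some page at an interior point of an edge. Take $s_0$ and $s_{2r}$ close to $0$ and $1$. Then an open set of pages meets $F_{s_0}$ in a curve of $\mathcal D_0$, and an open set of pages meets $F_{s_{2r}}$ in a curve of $\mathcal D_1$.

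Next put the pages in general position. By uniqueness of tubular neighborhoods, we may assume that near each critical point of $h|K$ the binding is the $x$-axis, the pages are half-planes, and $h=\text{const}+z\pm(x^2+y^2)$. Then the pages have no saddles near $K$. Away from $K$, perturb so that the one-parameter family $h|\Sigma_\theta$ is generic in the sense of Cerf [Cf].

For $t\in[s_0,s_{2r}]$, each $\Sigma_\theta\cap F_t$ is now a graph with at most two vertices of valence greater than two, and these have valence four. Its components have $b_1\le3<2g$, so it misses an essential curve of $F_t$. Compactness gives:

**(G)** *A sector of sufficiently small angle carries no level in $[s_0,s_{2r}]$.*

We will choose a level $s_{2i+1}$ between the minima and the maxima of each block. The $s_j$ are the *cut levels*, and the intervals $[s_{j-1},s_j]$ are the *slabs*. Over a slab, each component of $K$ is either monotone or has exactly one critical point. We call an arc of the second kind a *cap*.

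Take a page transverse to the cut levels. Cut it along its arcs of intersection with these levels, ignoring the circles of intersection. We call the resulting surfaces *pieces*, and the arcs of $K$ in their boundaries *$K$-sides*. A disk with one $K$-side is a *bigon*. A disk with two $K$-sides is a *rectangle*. Every piece other than a rectangle is *special*.

**Lemma 4.1.** *The levels $s_{2i+1}$ can be chosen so that, in every page transverse to the cut levels, the special pieces have at most $14n+2$ $K$-sides in total.*

*Proof.* Fix a block, and let $J$ be the open interval between its minima and its maxima. For $t\in J$, an *upper disk* is a disk in a page transverse to $F_t$ whose boundary consists of two arcs. One is an arc of intersection with $F_t$. The other is an arc of $K$ whose only critical point is a maximum of this block. Define *lower disks* in the same way, using minima.

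Having an upper disk is an open condition on $t$, and it holds near the top of $J$. Having a lower disk is open, and holds near the bottom. So some $t\in J$ has disks of neither kind or of both kinds. Take this $t$ as the cut level.

Suppose it has both, and choose any upper disk and any lower disk. Moving one to a nearby page, we may assume that they meet only in common endpoints of their arcs of $K$. Isotope $K$ across both disks.

- If the arcs share no endpoint, this moves the maximum just below $t$ and the minimum just above $t$.
- If they share one endpoint, it cancels the two critical points.

Both contradict minimality. So the two arcs form a component of $K$ contained in this block. As this holds for every such pair of disks, both arcs are uniquely determined. Each page therefore has at most two bigons at this level. Since $K$ has at most $n+1$ components, each page has at most $2n+2$ bigons altogether.

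Let $e(P)$ be the number of $K$-sides of a piece $P$. Counting Euler characteristic gives
$$\sum_P\left(\tfrac12e(P)-\chi(P)\right)=-\chi(\Sigma)\le n-1 .$$
A bigon contributes $-\frac12$, a rectangle contributes $0$, and any other piece contributes at least $e(P)/6$. So those other pieces have at most $12n$ $K$-sides in total. ∎

### A finite set of pages

Choose a finite set $\Theta$ of pages with the following properties.

- They are transverse to the cut levels. Over $[s_0,s_{2r}]$, the function $h$ is Morse on each of them, with no critical point on the boundary.
- By (G), no sector between consecutive pages of $\Theta$ carries a level in $[s_0,s_{2r}]$.
- One of them contains a curve of $\mathcal D_0$ in $F_{s_0}$, and one contains a curve of $\mathcal D_1$ in $F_{s_{2r}}$.

We have no bound on $|\Theta|$. Call $t\in[s_0,s_{2r}]$ *regular* if $F_t$ is transverse to $K$ and to all pages of $\Theta$. All but finitely many values are regular.

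A union $Z$ of at most $k$ pages of $\Theta$ is *admissible*. A *level cycle* is an essential simple closed curve in a regular level $F_t$ that lies in an admissible union. Let $P(t)$ be the set of isotopy classes of level cycles in $F_t$.

**Lemma 4.2.** *Let $t$ be regular and let $Z$ be any nonempty union of pages of $\Theta$.*

1. *$Z\cap F_t$ is inessential if and only if a sector of $Z$ carries $t$.*
2. *If $Z\cap F_t$ is essential, then some union of at most three pages of $Z$ already has essential intersection with $F_t$.*
3. *$P(t)\neq\emptyset$.*

*Proof.* Part 1 holds because a graph is inessential exactly when it misses a spine.

For part 2, suppose all unions of at most three pages have inessential intersection. List the pages as $\theta_0<\dots<\theta_q=\theta_0+1$. By part 1, the sector $(\theta_0,\theta_q)$ carries $t$. Take the least $j$ such that $(\theta_0,\theta_j)$ carries $t$. Some sector of the pages $\theta_0,\theta_{j-1},\theta_j$ carries $t$, and it can only be $(\theta_{j-1},\theta_j)$. So $Z\cap F_t$ is inessential.

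Part 3 follows by applying parts 1 and 2 to all of $\Theta$. ∎

## 5. The level graphs

Fix an admissible $Z$. For regular $t$, let $G_t=Z\cap F_t$. Its vertices are the points of $K\cap F_t$, its edges are arcs in pages, and it may also contain circles. The cyclic order at a vertex is the order of the pages or its reverse, according to the direction in which $K$ crosses $F_t$.

Let $m_j$ be the number of $K$-sides over the $j$th slab of special pieces of the pages of $Z$. By Lemma 4.1,
$$\sum_j m_j\le m:=k(14n+2).$$

We describe $G_t$ in a slab $[s,s']$ containing maxima. For a slab containing minima, reverse $h$ and exchange $\mathcal D_0$ and $\mathcal D_1$ in all statements.

Each edge lies in a piece. When $t$ is an endpoint of the slab, we use the piece on the side of the slab. The two $K$-sides of a rectangle are either both monotone or both caps. So, apart from circles, $G_t$ consists of three parts.

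- The *special edges* are those in special pieces. There are at most $m_j$ of them.
- The graph $V_t$ consists of the vertices on monotone arcs and the edges in rectangles with monotone $K$-sides. As a ribbon graph, it is the same for all regular $t$ in the slab.
- The graph $U_t$ consists of the vertices on caps and the edges in rectangles whose $K$-sides are caps. It is disjoint from $V_t$.

A rectangle whose $K$-sides are caps is *intact* at $t$ if it contains two edges of $G_t$ joining one cap to the other. Otherwise each edge in it joins the two vertices on a single cap. We call such an edge a *fold*. At $t=s$, all these rectangles are intact.

Define an abstract graph $Q_t$. Its vertices are the caps that rise above $t$, and its edges are the rectangles intact at $t$. Then $U_t$ is the union of the folds and a double cover $\widetilde Q_t$ of $Q_t$.

Let $X_t\subset Z$ be the union of

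- the parts of the caps above $t$;
- the middle parts of the intact rectangles, between their two edges;
- the half-disks that the folds cut off from the rectangles.

Then $X_t$ is homotopy equivalent to $Q_t$, and near $U_t$ it lies above $F_t$. Since edges at different levels are disjoint, $Q_{t'}\subset Q_t$ and $X_{t'}\subset X_t$ for $t<t'$. For a component $X$ of $X_t$, write $\partial X=X\cap U_t$.

**Lemma 5.1.** *The graph $\widetilde Q_t$ does not fill.*

*Proof.* As a ribbon graph, $\widetilde Q_t$ is a subgraph of $\widetilde Q_s$. So we may take $t=s$. Suppose a component $X$ of $X_s$ has filling $\partial X$. This $X$ is an interval bundle over a graph.

If the bundle is trivial, its two ends are mirror-image ribbon graphs. They then have disjoint neighborhoods of genus $g$ in $F$, which is impossible.

If it is twisted, then $\partial X$ is connected and its complementary regions are disks. Every circle of $X\cap F_s$ lies in one of these disks. Surger the rectangles along innermost circles, discarding spheres, until $X$ is properly embedded in the handlebody $h^{-1}[s,1]$.

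A regular neighborhood of $X$ is now a twisted interval bundle over a surface $S$. The surface $S$ is nonorientable because $M$ is orientable. Close off each boundary circle of $S$ with half of a vertical annulus and a complementary disk in $F_s$. This embeds a closed nonorientable surface in a handlebody, which is impossible. ∎

**Lemma 5.2.** *Let $X$ be a component of $X_t$ that contains a fold.*

1. *$\partial X$ is connected, and $\pi_1(\partial X)\to\pi_1(X)$ is onto.*
2. *Suppose that $d(P(t),\mathcal D_1)>2$, and that all circles of $G_t$ lying in $X$ are inessential in $F_t$. Then the inclusion $\partial X\to F_t$ extends to a map $X\to F_t$.*

*Proof.* Choose a fold $f$ in $X$ and a spanning tree of the corresponding component of $Q_t$. Let $T\subset\partial X$ be the tree formed by $f$ and the two lifts of the spanning tree. The half-disk of $f$ and the rectangles of the spanning tree form a contractible complex, which deformation retracts to $T$.

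So, relative to $\partial X$, the space $X$ is homotopy equivalent to $\partial X$ with 2-cells attached. There is one for each remaining fold or rectangle. This proves part 1. Each attaching loop lies in a connected graph $T'\subset\partial X$ obtained from $T$ by adding at most two edges.

For part 2, we show that each attaching loop is null-homotopic in $F_t$. On the subdisks of $X$ bounded by outermost circles of $G_t$, replace the inclusion by maps into $F_t$. This shows that the loop is null-homotopic in $h^{-1}[t,1]$.

Suppose it is not null-homotopic in $F_t$. Then $T'$ contains a level cycle. By the loop theorem, a regular neighborhood of $T'$ in $F_t$ contains a curve of $\mathcal D_1$. Since $b_1(T')\le2<2g$, some essential curve misses this neighborhood. Hence $d(P(t),\mathcal D_1)\le2$, a contradiction. ∎

**Lemma 5.3.** *If $U_t$ fills, then $d(P(t),\mathcal D_1)\le2$.*

*Proof.* By Lemma 5.1, the filling component contains a fold. So it is $\partial X$ for some $X$ as in Lemma 5.2. The circles of $G_t$ miss it, so they are inessential.

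If $d(P(t),\mathcal D_1)>2$, then the surjection $\pi_1(\partial X)\to\pi_1F$ factors through $\pi_1X$. The fundamental group of a component of $\widetilde Q_t\cap X$ has index at most two in $\pi_1X$. That component therefore fills, contrary to Lemma 5.1. ∎

Call a regular value $t$ *wild* if $U_t$ fills for some admissible $Z$, and *tame* otherwise. At a cut level there are no folds. So, by Lemma 5.1, cut levels are tame with respect to either adjacent slab.

**Lemma 5.4.** *If $t$ is tame and $Z$ is admissible, then some essential simple closed curve $\gamma_t\subset F_t$ crosses $G_t$ in at most $m$ points, all in edges outside $U_t$.*

*Proof.* Let $t$ lie in the $j$th slab. Delete the special edges, and delete $w(V_t)$ edges from $V_t$ so that it no longer fills. By tameness, what remains of $G_t$ does not fill. The number of deleted edges is at most
$$m_j+w(V_t)=m_j+w(V_{s_{j-1}})\le m_j+w(G_{s_{j-1}}).$$
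We have $w(G_{s_0})=0$, because $K$ misses $F_{s_0}$. Applying the inequality successively at the cut levels shows that at most $m_1+\dots+m_j\le m$ edges were deleted. Choose $\gamma_t$ to meet only deleted edges, at most once each. ∎

**Lemma 5.5.** *Let $t,t'$ be regular values with at most one nonregular value between them. If $t$ is tame, then $P(t)\cup P(t')$ has bounded diameter.*

*Proof.* Fix an admissible $Z$. After an isotopy, $G_t$ and $G_{t'}$ agree outside disjoint disks whose boundaries meet them in at most $10k$ points in total. Indeed, there are four points for each of at most $2k$ saddles, and at most $2k$ points for a critical point of $h|K$.

The union of these boundary circles with the part of $\gamma_t$ outside the disks is an essential graph. So it contains an essential simple closed curve that meets each of $G_t$ and $G_{t'}$ at most $m+10k$ times. Hence all level cycles of $Z$ at $t$ and $t'$ are a bounded distance apart.

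Now take two level cycles in different admissible unions. By Lemma 4.2(2) and the preceding paragraph, each is a bounded distance from a level cycle at the same level lying in at most three pages. These two new cycles lie in one admissible union, since $k\ge6$. ∎

## 6. Finding the sectors

**Lemma 6.1.** *If $d(F)$ exceeds a bounded constant, then there are regular values $a\le b$ such that:*

1. *every regular $t\in[a,b]$ is tame and has $d(P(t),\mathcal D_0\cup\mathcal D_1)>2$;*
2. *$d(P(a),\mathcal D_0)$ and $d(P(b),\mathcal D_1)$ are bounded.*

*Proof.* Tameness and $P(t)$ are constant on each interval of regular values. Label a wild interval $1$ if its slab contains maxima, and $0$ if its slab contains minima. Label a tame interval $i$ if $d(P(t),\mathcal D_i)\le2$.

By Lemma 5.3, every interval labeled $i$ has $d(P(t),\mathcal D_i)\le2$. The first interval is labeled $0$ and the last is labeled $1$.

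When $d(F)$ is large, no interval has both labels, and adjacent intervals do not have opposite labels. If one of the intervals is tame, this follows from Lemma 5.5. If both are wild, they lie in the same slab, because cut levels are tame.

So some nonempty string of unlabeled intervals is preceded by a $0$ and followed by a $1$. Choose $a$ and $b$ in its first and last intervals. Part 2 follows from Lemma 5.5. ∎

Fix such an interval $[a,b]$. We will use the following observation repeatedly.

**Replacing disks.** Let $\Lambda$ be the closed surface formed by two pages of $\Theta$, and let $t\in[a,b]$ be regular. Then a circle of $\Lambda\cap F_t$ that bounds a disk in $\Lambda$ is inessential in $F_t$. Otherwise, take a circle in that disk which is innermost among those essential in $F_t$. It is null-homotopic on one side of $F_t$. By Dehn's lemma it belongs to $\mathcal D_0\cup\mathcal D_1$, contrary to Lemma 6.1.

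Now let $t<t'$ be regular values in $[a,b]$, and consider a disk in $\Lambda$ that lies in $F\times[t,t']$ near its boundary. Replace the subdisks bounded by outermost interior circles of intersection with $F_t\cup F_{t'}$ by maps into these levels. This shows that the projection of its boundary to $F$ is null-homotopic.

In particular, suppose that edges at $t$ and $t'$ cobound a strip in a page whose other two sides are monotone arcs of $K$. Then the two edges are homotopic in $F$, with endpoints sliding along the projections of those arcs.

**Proposition 6.2.** *Let $Z$ be admissible. The regular values $t\in[a,b]$ for which $G_t$ is essential can be divided into a bounded number of classes, so that the union of the sets $P(t)$ over each class has bounded diameter.*

*Proof.* Each $P(t)$ has bounded diameter by Lemma 5.5, so we may disregard a bounded number of values. In particular we disregard $a$ and $b$. Adding a page if necessary, assume that $Z$ has at least two pages.

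*Case 1: $G_t$ does not fill.* An essential curve of $F_t$ lies in some sector of $Z$. Let $\Lambda$ be the boundary of this sector. If $\Lambda\cap F_t$ were inessential, a spine missing it would meet that curve. The spine would then lie in the sector and miss $G_t$, which is impossible. So $\Lambda\cap F_t$ contains a level cycle $c_t$. By the observation above, $c_t$ is essential in $\Lambda$.

There are at most $k$ choices of $\Lambda$, each of genus at most $n$. The curves $c_t$ on a given $\Lambda$ are disjoint, so they fall into a bounded number of parallelism classes.

Suppose $c_t$ and $c_{t'}$ cobound an annulus in $\Lambda$. If the annulus meets $F_a\cup F_b$ in no core circle, then replacing disks shows that $c_t$ and $c_{t'}$ are homotopic in $F$. Otherwise the same argument, applied to the core circle nearest $c_t$, shows that $c_t\in P(a)\cup P(b)$. This settles Case 1.

*Case 2: $G_t$ fills, and $t$ lies in a slab with $m_j=0$.* These slabs form at most $m+1$ strings of consecutive slabs. Consider the intersection of one string with $[a,b]$.

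By tameness, the filling component of $G_t$ lies in $V_t$. It therefore persists throughout the slab, with the same ribbon structure. On entering the next slab of the string, in either direction, it again lies in the graph $V$ of that slab. By replacing disks, its cycles keep their homotopy classes in $F$ while the level stays in $[a,b]$. So all the sets $P(t)$ under consideration in this string have a common element.

*Case 3: $G_t$ fills, and $t$ lies in a slab with $m_j>0$.* There are at most $m$ such slabs. Fix one, say a slab $[s,s']$ containing maxima, and disregard its endpoints.

Split the $K$-sides of special pieces over this slab at their maxima. This gives at most $2m$ monotone strands. Call two special edges *parallel* if they are isotopic in a page with endpoints remaining on their strands. The special edges in a page, taken over all regular levels of the slab, are disjoint. By Euler characteristic, they fall into a bounded number of parallelism classes.

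Call a component $C$ of $Q_s$ *relevant* if one of its caps is a $K$-side of a special piece. There are at most $m$ relevant components. Define the *type* of $t$ to consist of

- the set of parallelism classes of special edges of $G_t$; and
- the set of relevant components $C$ with $C\subset Q_t$.

The number of types is bounded. Let $t<t'$ be values of the same type at which the graphs fill. We show that $d(P(t),P(t'))$ is bounded.

**Claim.** Slide the vertices of $G_{t'}$ down $K$ to $F_t$. With this motion of endpoints, each edge of the filling component of $G_{t'}$ is homotopic in $F$ to a path in $G_t$. Edges outside $U_{t'}$ give distinct single edges outside $U_t$, and edges of $U_{t'}$ give paths in $U_t$.

For special edges and edges of $V_{t'}$, this follows by replacing disks in the strips between the two levels.

An edge of $U_{t'}$ in the filling component comes from a relevant component $C$. Indeed, any other component of $Q_s$ contributes a union of components of $G_{t'}$ lying in $U_{t'}$, and these do not fill. If $C\subset Q_{t'}$, we again use a strip.

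Otherwise $C\not\subset Q_t$ as well, since the types agree. Every component of $X_t$ or $X_{t'}$ coming from $C$ then contains a fold. This is because $C$ is connected, so one of the caps of that component lies on a rectangle that is no longer intact.

Let $X$ be the component of $X_t$ containing our edge. Define a map $X\to F$ in three steps.

1. On $\partial X$, on $X\cap U_{t'}$, and on the arcs of $K\cap X$ between the two levels, use the projection to $F$.
2. Extend over $X\cap X_{t'}$ by Lemma 5.2(2). Its hypotheses hold by Lemma 6.1 and the observation on replacing disks.
3. The rest of $X$ consists of disks in pages that lie in $F\times[t,t']$ near their boundaries. Extend over these by replacing disks.

By Lemma 5.2(1), our edge, prolonged down $K$ to level $t$, is homotopic in $X$ relative to its endpoints to a path in $\partial X\subset U_t$. Applying the map $X\to F$ proves the claim.

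Now take a level cycle $c$ in the filling component of $G_{t'}$. By the claim, it is homotopic to a closed path in $G_t$ that traverses each edge outside $U_t$ at most once. So its intersection number with the curve $\gamma_t$ of Lemma 5.4 is at most $m$. A level cycle in $G_t$ also meets $\gamma_t$ at most $m$ times. Hence $d(P(t),P(t'))$ is bounded. ∎

### Proof of Theorem B

Let $R\ge1$ be a bounded integer that exceeds both the number of classes and the diameters in Proposition 6.2. Put $N=(2k+2)R$.

By Lemmas 5.5 and 6.1, as $t$ runs from $a$ to $b$, the sets $P(t)$ move in bounded steps from a bounded neighborhood of $\mathcal D_0$ to a bounded neighborhood of $\mathcal D_1$. So if $d(F)$ is at least a suitable constant $D(g,n)$, we can choose $N$ regular values in $[a,b]$ whose sets $P(t)$ are pairwise more than $R$ apart. By Proposition 6.2, each admissible $Z$ has essential intersection with at most $R$ of the chosen levels.

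List the pages of $\Theta$ as $\theta_0<\dots<\theta_q=\theta_0+1$. Let $\nu(i,j)$ be the number of chosen levels carried by the sector $(\theta_i,\theta_j)$, and put $\nu(i,i)=0$. Then
$$\nu(0,q)\ge N-R,\qquad \nu(i,i+1)=0,$$
$$\nu(i,l)\le\nu(i,j)+\nu(j,l)+R\qquad(i\le j\le l).$$
The equality is part of the choice of $\Theta$. The two inequalities follow from Lemma 4.2(1), applied to one page and to at most three pages respectively. For the second, recall that disjoint sectors cannot carry the same level.

Put $i_0=0$. As long as $\nu(i_{p-1},q)>0$, let $i_p>i_{p-1}$ be the least index with $\nu(i_{p-1},i_p)>0$. Splitting the sector at $i_p-1$ and at $i_p$ gives
$$\nu(i_{p-1},q)\le\nu(i_p,q)+2R .$$
Hence $\nu(i_p,q)\ge N-(2p+1)R>0$ for $p\le k$, and the construction continues for $k$ steps.

The $k$ sectors $(\theta_{i_{p-1}},\theta_{i_p})$ are disjoint, and each carries a level. By Proposition 3.1, $\operatorname{genus}(\Sigma)\ge g$ and $b_1(\Sigma)\ge3g$. ∎
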